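\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\bS}{\overline{S}}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Chow stability of general projections]{Chow stability of general projections and K-semistability}
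\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Chow stability; general projection; K-semistability; linear system}
\subjclass{Primary 14L24; Secondary 14N05, 32Q26.}

\begin{document}

\begin{abstract}
Let $H$ be an ample and base point free linear system on a projective variety. We determine, up to a lower order term, how far $H$ must be cut down in order that a general subsystem be Chow stable. As an application, we characterise K-semistability by the stability of projective models in Mumford's sense: a polarised manifold of dimension $n \ge 2$ is K-semistable if and only if its $m$th embedding becomes Chow stable after a general projection from $o(m^{n-1})$ points. For an arbitrary polarised manifold, $O(m^{n-1})$ points suffice. We bound the constant from above by scalar curvature and from below by Donaldson--Futaki invariants. Finally, we show that the two bounds agree for the plane blown up in a point.
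\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex projective variety of dimension $n \ge 1$ and $L \to X$ an ample line bundle. A subspace $H \subseteq H^0(X, L)$ which generates $L$ defines a finite morphism $\psi_H \colon X \to \PP H^\vee$. Following Mumford \cite{Mum}, we make the following definition.

\begin{definition}
The generating subspace $H$ is \textsl{Chow (semi)stable} if the Chow form of the cycle $(\psi_H)_* [X]$ is (semi)stable for the action of $\mathrm{SL}(H)$.
\end{definition}

Deciding which varieties have stable projective models is a basic problem of geometric invariant theory. It has been studied mainly for the complete systems $H_m := H^0(X, L^m)$ with $m \gg 0$. For $X$ smooth, Donaldson \cite{Don01} proved that these are stable if $c_1(L)$ contains a K\"ahler metric of constant scalar curvature and the automorphism group of $(X, L)$ is discrete. In the other direction, if the $H_m$ are semistable then $(X, L)$ is K-semistable \cite{RT}. The converse is false: Ono, Sano and Yotsutani \cite{OSY} found a K\"ahler--Einstein Fano manifold which is asymptotically Chow unstable.

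Thus K-semistability, although defined by a limit of Hilbert--Mumford weights, is not detected by the stability of the complete systems. One response has been to replace Mumford's notion by another, as in Paul's theory of pairs \cite{Pau}. We keep Mumford's notion and vary the linear system instead.

\begin{question} \label{MainQuestion}
Is K-semistability equivalent to the Chow stability of suitable projective models of $(X, L)$? When $H_m$ is unstable, how many sections must be discarded to obtain a stable model?
\end{question}

The aim of this article is to answer Question \ref{MainQuestion}. Write $c_m$ for the smallest codimension of a Chow semistable generating subspace of $H_m$.

\begin{theorem*}[Theorem \ref{Characterisation}]
Let $(X, L)$ be a polarised manifold of dimension $n \ge 2$. The following are equivalent.
\begin{enumerate}
\item $(X, L)$ is K-semistable.
\item $c_m = o(m^{n-1})$.
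\item For each $\varepsilon > 0$ and all $m \gg 0$, a general subspace of $H_m$ of any codimension at least $\varepsilon m^{n-1}$ and dimension at least $16^{2n+1}$ is Chow stable.
\end{enumerate}
\end{theorem*}

\noindent No assumption is made on automorphisms. Recall that $\dim H_m$ has order $m^n$, so the proportion of sections discarded in (2) is $o(1/m)$.

We now describe the contents. In {\S} \ref{Prelims} we collect facts on Chow weights and K-semistability. In {\S} \ref{StableRank} we attach to any generating subspace $H$ a real number $\nu(H)$, its \textsl{stable rank}, with the property that $H$ is semistable exactly when $\nu(H) \ge \dim H$. It is easy to see that no subspace of dimension greater than $\nu(H)$ is semistable. The central result, proven in {\S} \ref{Existence}, is that this is essentially the only obstruction.

\begin{theorem*}[Theorem \ref{Threshold}]
Let $X$ be any projective variety of dimension $n$, and $H$ a generating space of sections of an ample line bundle. Suppose that
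\[
16^{2n+1} \ \le \ v \ \le \ \dim H \quad \hbox{and} \quad v + (n + 130) \, v^{\frac{n}{2n+1}} \ \le \ \nu(H) .
\]
Then a general subspace of $H$ of dimension $v$ is Chow stable.
\end{theorem*}

\noindent The constants depend only on $n$; not on the degree or the singularities of $X$. It follows for instance that every projective variety has Chow stable embeddings which use a fixed positive proportion of the sections of $L^m$ (Corollary \ref{AnyVariety}). By contrast, the complete systems are unstable as soon as $X$ has a point of multiplicity greater than $(n+1)!$ \cite[{\S} 3]{Mum}.

The closest earlier results known to us concern other notions of stability. Mistretta \cite{Mis} showed that general subsystems of low codimension on a curve have semistable kernel bundles. Castorena and Hitching \cite[{\S} 4]{CH} showed that a general projection of a sufficiently ample scroll over a curve is linearly stable. Their method is to compare the codimension of a Schubert condition on the centre of projection with the dimension of a family of curvilinear subschemes. We use a count of the same type. For Chow stability, however, one must allow base schemes of any dimension and with any nonreduced structure. We handle all of these at once by parametrising \emph{integrally closed} subspaces of $H$, each of which is determined by $n+1$ sections. The count gives no information on the few largest weights of a one-parameter subgroup, and these are controlled separately by a volume estimate.

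In {\S} \ref{Manifolds} we estimate $\nu(H_m)$ for smooth $X$. Let $S(\omega)$ be the scalar curvature of a K\"ahler form $\omega \in c_1(L)$ and $\bS$ its average.

\begin{theorem*}[Theorem \ref{Bounds}]
Let $(X, L)$ be a polarised manifold of dimension $n \ge 2$. For every test configuration with $\DF < 0$ and every K\"ahler form $\omega \in c_1(L)$, we have
\[
\frac{-\DF}{J} \ \le \ \frac{2 \cdot n!}{L^n} \cdot \limsup_{m \to \infty} \frac{c_m}{m^{n-1}} \ \le \ \bS - \min_X S(\omega) .
\]
\end{theorem*}

\noindent To deduce the characterisation of K-semistability, we use results of Chen and Cheng \cite{CC} and of Tian and Zhang \cite{TZ}, the latter resting on work of Trusiani. These are stated in Theorem \ref{Analytic} and are needed nowhere else.

We finish in {\S} \ref{Example} with the anticanonically polarised blowup of $\PP^2$ in a point, for which $c_m \sim \frac{2}{5} m$ and both bounds are sharp.

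Two points are left open. We do not know the optimal error term in Theorem \ref{Threshold}. Also, we do not prove that the best lower and upper bounds in Theorem \ref{Bounds} always coincide. These two quantities are compared by Sha \cite{Sha} in connection with metrics of positive scalar curvature. Whenever they agree, Theorem \ref{Bounds} gives the exact value of $\limsup c_m / m^{n-1}$.

\section{Preliminaries} \label{Prelims}

We work over $\C$. Throughout, $X$ is an integral projective variety of dimension $n \ge 1$, the line bundle $L \to X$ is ample, and $H \subseteq H^0(X, L)$ is a generating subspace of dimension $N$. Passing to the normalisation does not change the cycle $(\psi_H)_* [X]$, so in proofs we assume that $X$ is normal.

\subsection{Filtrations and Chow weights}

A \textsl{filtration} $F$ of $H$ is given by a basis $s_1, \ldots, s_N$ and integers $w_1 \ge \cdots \ge w_N$, called the \textsl{weights}. For real $\lambda$, we let $F^\lambda$ be the span of the $s_i$ with $w_i \ge \lambda$. We write
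\[
\max F \ := \ w_1 \quad \hbox{and} \quad \avg F \ := \ \frac{1}{N} \sum_{i=1}^N w_i ,
\]
and call $F$ \textsl{trivial} if $w_1 = w_N$. For an integer $b \le w_1$, the \textsl{truncation} $F_b$ has the same basis and weights $\min \{ w_i, b \}$. Note that $\max F_b = b$ and
\begin{equation} \label{LayerCake}
N \cdot ( b - \avg F_b ) \ = \ \int_{-\infty}^b \left( N - \dim F^\lambda \right) d\lambda .
\end{equation}

Let $t$ be the coordinate on $\PP^1$, and $\mathfrak{a}$ the ideal on $X \times \PP^1$ which is cosupported on $t = 0$ and generated there by the $t^{w_1 - w_i} s_i$. If $\Delta$ is the exceptional divisor of the normalised blowup of $\mathfrak{a}$, we set
\[
E(F) \ := \ w_1 + \frac{(L - \Delta)^{n+1}}{(n+1) \, L^n} .
\]
By the projection formula, $E(F)$ is unchanged on replacing $X$ by $\psi_H (X)$. The numerical criterion \cite[Theorem 2.9]{Mum} then reads as follows.

\begin{theorem}[Mumford] \label{Criterion}
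The subspace $H$ is Chow semistable if and only if $E(F) \ge \avg F$ for all filtrations $F$ of $H$. It is Chow stable if and only if the inequality is strict for all nontrivial $F$.
\end{theorem}

We will need a description of $E(F)$ by valuations. Let $\xi$ range over the real valuations of $\C(X)$ which are trivial on $\C$, including the trivial valuation. For a section $s$ of a line bundle, $\xi(s) \ge 0$ is defined using a local generator at the centre of $\xi$. Put
\[
\varphi_F (\xi) \ := \ \max_i \left( w_i - \xi(s_i) \right) \ = \ \max \left\{ \lambda - \xi(s) : 0 \ne s \in F^\lambda \right\} .
\]
At the trivial valuation $\varphi_F$ takes the value $w_1$, and $\varphi_F \ge w_N$ everywhere since $H$ generates $L$. Define
\[
R_k^\lambda (F) \ := \ \left\{ s \in H^0(X, L^k) : \xi(s) + k \varphi_F (\xi) \ge \lambda \hbox{ for all } \xi \right\} .
\]
Clearly $F^\lambda \subseteq R_1^\lambda (F)$ and $R_k^\lambda (F) \cdot R_l^{\lambda'} (F) \subseteq R_{k+l}^{\lambda + \lambda'} (F)$.

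For an integer $\lambda \le k w_1$, a section $s$ belongs to $R_k^\lambda (F)$ precisely when $t^{k w_1 - \lambda} s$ is integral over $\mathfrak{a}^k$. So this is the filtration of the test configuration defined by the normalised blowup above. By \cite[{\S\S} 5 and 7]{BHJ17}, the limit
\[
\tau_F (\lambda) \ := \ \lim_{k \to \infty} \frac{\dim R_k^{k \lambda} (F)}{h^0(X, L^k)}
\]
exists for $\lambda \ne w_1$, and $E(F)$ is the barycentre of the probability measure $-d\tau_F$. The function $\tau_F$ is nonincreasing, equal to $1$ for $\lambda < w_N$, and equal to $0$ for $\lambda > w_1$. Hence
\begin{equation} \label{Barycentre}
E(F) \ = \ \lambda_0 + \int_{\lambda_0}^\infty \tau_F (\lambda) \, d\lambda \quad \hbox{for any } \lambda_0 \le w_N .
\end{equation}
In particular $w_N \le E(F) \le w_1$. Moreover, if $F$ and $G$ are filtrations of any two generating subspaces of $H^0(X, L)$, then
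\begin{equation} \label{Monotone}
\varphi_F \le \varphi_G \quad \Longrightarrow \quad \tau_F \le \tau_G \ \hbox{ and } \ E(F) \le E(G) .
\end{equation}

\subsection{Truncation}

The next lemma says that raising even a single weight has a definite effect on $E(F)$, independently of $N$. It is an elementary case of the Brunn--Minkowski concavity of $\tau_F^{1/n}$; compare \cite{BC} and \cite[{\S} 5]{BHJ17}.

\begin{lemma} \label{Truncation}
Let $F$ be a filtration and $b \le \max F$ an integer, and set $T := \max F - b$. Suppose that $E(F_b) \ge b - \delta$, where $\delta \ge 0$ and $T + \delta > 0$. Then
\[
E(F) \ \ge \ E(F_b) + \frac{T^{n+1}}{2 (n+1) (T + 2\delta)^n} .
\]
\end{lemma}

\begin{proof}
By continuity we may assume that $\delta > 0$. Put $\lambda_1 := b - 2\delta$. By (\ref{Barycentre}),
\[
\delta \ \ge \ b - E(F_b) \ = \ \int_{-\infty}^b \left( 1 - \tau_{F_b} (\lambda) \right) d\lambda \ \ge \ 2\delta \left( 1 - \tau_{F_b} (\lambda_1) \right) .
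\]
With (\ref{Monotone}), this gives $\tau_F (\lambda_1) \ge \tau_{F_b} (\lambda_1) \ge \frac{1}{2}$.

Now let $\lambda_1 < \lambda < w_1$, and set $z := \frac{w_1 - \lambda}{T + 2\delta}$ and $l := \lfloor zk \rfloor$. As $(k - l) w_1 + l \lambda_1 \ge k\lambda$, multiplication by $s_1^{k-l}$ is an injection
\[
R_l^{l \lambda_1} (F) \ \hookrightarrow \ R_k^{k \lambda} (F) .
\]
Letting $k \to \infty$, we obtain $\tau_F (\lambda) \ge \frac{1}{2} z^n$. Since $\tau_F \ge \tau_{F_b}$, and $\tau_{F_b}$ vanishes for $\lambda > b$, it follows from (\ref{Barycentre}) that
\[
E(F) - E(F_b) \ \ge \ \frac{1}{2} \int_b^{w_1} \left( \frac{w_1 - \lambda}{T + 2\delta} \right)^n d\lambda \ = \ \frac{T^{n+1}}{2 (n+1) (T + 2\delta)^n} . \qedhere
\]
\end{proof}

\subsection{K-semistability and scalar curvature} \label{RecallK}

Suppose here that $X$ is smooth, and write $H_m := H^0(X, L^m)$ and $N_m := \dim H_m$. Test configurations are taken to be normal and ample. A test configuration $(\cX, \cL)$ for $(X, L)$ induces a filtration $F_{(m)}$ of $H_m$. For sufficiently divisible $m$, we have
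\begin{equation} \label{TestConfig}
\begin{gathered}
E(F_{(m)}) \ = \ m e , \qquad \max F_{(m)} \ = \ m (e + J) , \\
\avg F_{(m)} \ = \ m e - \tfrac{1}{2} \DF + O(m^{-1}) ,
\end{gathered}
\end{equation}
where $e$, $J \ge 0$ and $\DF$ do not depend on $m$, and $E$ is computed with $L^m$ in place of $L$; see \cite[{\S\S} 3 and 7]{BHJ17}. The number $\DF$ is the \textsl{Donaldson--Futaki invariant}, and $J$ is the non-Archimedean $J$-functional. One says that $(X, L)$ is \textsl{K-semistable} if $\DF \ge 0$ for all test configurations.

For a K\"ahler form $\omega \in c_1(L)$ with Ricci form $\rho \in c_1(X)$, we normalise the scalar curvature as $S(\omega) := \tr_\omega \rho$. Its average $\bS = -n K_X \cdot L^{n-1} / L^n$ is independent of $\omega$, and by Riemann--Roch
\begin{equation} \label{RR}
N_m \ = \ \frac{L^n}{n!} \left( m^n + \frac{\bS}{2} \, m^{n-1} \right) + O(m^{n-2}) .
\end{equation}

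\begin{theorem} \label{Analytic}
Let $(X, L)$ be a polarised manifold.
\begin{enumerate}
\item[(a)] {\rm (\cite[{\S} 2.5]{TZ})} If $(X, L)$ is K-semistable, then the K-energy has nonnegative slope along every finite energy geodesic ray.
\item[(b)] {\rm (\cite{CC})} Suppose that the K-energy has nonnegative slope along every finite energy geodesic ray. Then for each K\"ahler form $\chi \in c_1(L)$ and each $0 < t < 1$, there is a K\"ahler form $\omega \in c_1(L)$ with
\[
t \left( S(\omega) - \bS \right) \ = \ (1 - t) \left( \tr_\omega \chi - n \right) .
\]
\end{enumerate}
\end{theorem}

\noindent Part (a) is deduced in \cite{TZ} from Trusiani's entropy approximation theorem, which is recalled there as Theorem 2.2.

\section{The stable rank of a linear system} \label{StableRank}

We now introduce the invariant which governs the stability of subspaces of $H$. It is a ratio of weights of the same kind as Derksen's $G$-stable rank of a tensor \cite{Der}, from which we take the name.

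\begin{definition} \label{DefnNu}
The \textsl{stable rank} $\nu(H)$ is the largest real number $\nu$ such that
\[
\nu \cdot \left( \max F - E(F) \right) \ \le \ N \cdot \left( \max F - \avg F \right)
\]
for every filtration $F$ of $H$.
\end{definition}

This is finite, because $E(F) = \frac{1}{n+1}$ for the weights $(1, 0, \ldots, 0)$. By Theorem \ref{Criterion}, the subspace $H$ is semistable if and only if $\nu(H) \ge N$.

\begin{proposition} \label{Necessary}
If $V \subseteq H$ is a Chow semistable generating subspace, then $\dim V \le \nu(H)$.
\end{proposition}

\begin{proof}
Let $F$ be a filtration of $H$, and $F'$ the filtration of $V$ given by the spaces $F^\lambda \cap V$. By (\ref{Monotone}) and Theorem \ref{Criterion}, we have $E(F) \ge E(F') \ge \avg F'$. Writing $v := \dim V$, we obtain
\begin{multline*}
v \left( w_1 - E(F) \right) \ \le \ v \left( w_1 - \avg F' \right) \ = \ \int_{-\infty}^{w_1} \left( v - \dim (F^\lambda \cap V) \right) d\lambda \\
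\le \ \int_{-\infty}^{w_1} \left( N - \dim F^\lambda \right) d\lambda \ = \ N \left( w_1 - \avg F \right) . \qedhere
\end{multline*}
\end{proof}

A lower bound on $\nu(H)$ is furnished by the moment map. Suppose that $X$ is smooth and $\psi_H$ is an embedding, and choose a Hermitian inner product on $H$. Let $\omega_\FS \in c_1(L)$ be the induced Fubini--Study form on $X$. If $s_1, \ldots, s_N$ is any orthonormal basis, we define a Hermitian form $\mu$ on $H$ by
\[
\mu(s) \ := \ \frac{1}{L^n} \int_X \frac{|s|^2}{\sum_i |s_i|^2} \, \omega_\FS^n .
\]
Its trace is $1$. Write $\| \mu \|$ for its largest eigenvalue.

\begin{proposition} \label{MomentMap}
We have $\nu(H) \ge \| \mu \|^{-1}$.
\end{proposition}

\begin{proof}
By Gram--Schmidt, any filtration $F$ can be given by an orthonormal basis. For real $t$, set
\[
u_t \ := \ \log \frac{\sum_i e^{t w_i} |s_i|^2}{\sum_i |s_i|^2} .
\]
The Monge--Amp\`ere energy of $u_t$ is a convex function of $t$, whose slope at $+\infty$ is $E(F)$; see \cite{Zha}, or \cite[{\S} 3]{BHJ19}. Its derivative at $t = 0$ is $\frac{1}{L^n} \int_X \dot{u}_0 \, \omega_\FS^n = \sum_i w_i \mu(s_i)$. Hence $E(F) \ge \sum_i w_i \mu(s_i)$. As $\sum_i \mu(s_i) = 1$, it follows that
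\[
w_1 - E(F) \ \le \ \sum_i (w_1 - w_i) \mu(s_i) \ \le \ \| \mu \| \cdot N \left( w_1 - \avg F \right) . \qedhere
\]
\end{proof}

\section{Existence of Chow stable projective models} \label{Existence}

In this section we prove an approximate converse of Proposition \ref{Necessary}. The variety $X$ is again arbitrary.

\subsection{Integrally closed subspaces}

For a subspace $U \subseteq H$, write $\C[U]$ for the graded subalgebra of $\bigoplus_{k \ge 0} H^0(X, L^k)$ generated by $U$.

\begin{definition}
A subspace $U \subseteq H$ is \textsl{integrally closed} if every $s \in H$ which is integral over $\C[U]$ belongs to $U$.
\end{definition}

The following lemma explains the relevance of this notion.

\begin{lemma} \label{Saturation}
Let $V \subseteq H$ be a generating subspace and $F$ a filtration of $V$. Then there is a filtration $G$ of $H$ such that
\begin{enumerate}
\item[(a)] $G^\lambda$ is integrally closed and contains $F^\lambda$ for all $\lambda$; and
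\item[(b)] $E(G) = E(F)$ and $\max G = \max F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $G^\lambda := H \cap R_1^{\lceil \lambda \rceil} (F)$. This equals $H$ for $\lambda \ll 0$ and is zero for $\lambda > \max F$, so it defines a filtration with integer weights. Clearly $F^\lambda \subseteq G^\lambda$.

Suppose that $s \in H$ is integral over $\C[G^\lambda]$. Taking a homogeneous component of an integral equation, we have $s^k + a_1 s^{k-1} + \cdots + a_k = 0$ with $a_i \in \C[G^\lambda]_i$. Hence for each valuation $\xi$,
\[
\xi(s) \ \ge \ \min_{u \in G^\lambda} \xi(u) \ \ge \ \lceil \lambda \rceil - \varphi_F (\xi) .
\]
So $s \in G^\lambda$, which proves (a).

The inclusions $F^\lambda \subseteq G^\lambda$ give $\varphi_F \le \varphi_G$, and the definition of $G$ gives $\varphi_G \le \varphi_F$. Now (b) follows from (\ref{Monotone}) and by evaluating at the trivial valuation.
\end{proof}

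Next, we show that integrally closed subspaces of codimension $\ell$ depend on at most $(n+1) \ell$ parameters. Let $\cC_a \subseteq \Gr(a, H)$ be the set of integrally closed subspaces of dimension $a$.

\begin{lemma} \label{FewClosed}
For $a \ge n+1$, the set $\cC_a$ is constructible, of dimension at most $(n+1)(N - a)$.
\end{lemma}

\begin{proof}
For $0 \ne U \subseteq H$, let $Y_U \subseteq \PP U^\vee$ be the closure of the image of the rational map defined by $U$. Its homogeneous coordinate ring is $\C[U]$. Thus for $W \subseteq U$, the algebra $\C[U]$ is finite over $\C[W]$ if and only if $Y_U$ does not meet $\PP W^\perp$.

We claim that this is a constructible condition on the pair $(W, U)$. Being the closure of a projection of $\psi_H (X)$, the variety $Y_U$ has degree at most $d := L^n$. It is therefore cut out set-theoretically by forms of degree at most $d$. If these have no common zero on $\PP W^\perp$, then $\C[U] / (W)$ vanishes in degree $k := Nd$. Conversely, this vanishing implies finiteness. So the condition is that the multiplication maps
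\[
W \otimes \Sym^{k-1} U \ \to \ H^0(X, L^k) \quad \hbox{and} \quad \Sym^k U \ \to \ H^0(X, L^k)
\]
have the same rank, and the claim follows.

A subspace $U$ fails to be integrally closed exactly when there exists $U' \supset U$ of dimension $\dim U + 1$ with $\C[U']$ finite over $\C[U]$. By Chevalley's theorem, $\cC_a$ is constructible. The same is then true of
\[
I \ := \ \left\{ (W, U) \in \Gr(n+1, H) \times \cC_a : W \subseteq U \hbox{ and } \C[U] \hbox{ is finite over } \C[W] \right\} .
\]
Since $\dim Y_U \le n$, the fibre of $I$ over each $U \in \cC_a$ is a dense open subset of $\Gr(n+1, U)$. On the other hand, if $(W, U) \in I$ then $U$ is the set of all $s \in H$ which are integral over $\C[W]$. So $I \to \Gr(n+1, H)$ is injective. Therefore,
\[
\dim \cC_a + (n+1)(a - n - 1) \ \le \ (n+1)(N - n - 1) ,
\]
and the lemma follows.
\end{proof}

\subsection{General subspaces}

We now carry out a Schubert count as in \cite[{\S} 4]{CH}, with Lemma \ref{FewClosed} taking the place of the dimension of the curvilinear Hilbert scheme.

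\begin{proposition} \label{Transversality}
Let $V \subseteq H$ be a general subspace of dimension $v \ge n+1$. Then $V$ generates $L$. Moreover, for every integrally closed $U \subseteq H$ such that $j := \dim (U \cap V) > n+1$, we have
\[
N - \dim U \ \le \ (v - j) \left( 1 + \frac{n+1}{j - n - 1} \right) .
\]
\end{proposition}

\begin{proof}
The first statement holds because $v > n$. For the rest, fix $a \ge j > n+1$ and put $\ell := N - a$. For a given $U \in \cC_a$, the locus of $V \in \Gr(v, H)$ for which the map $V \to H/U$ has kernel of dimension $j$ is empty or of codimension $j (\ell - v + j)$. If
\[
j (\ell - v + j) \ > \ (n+1) \ell ,
\]
then by Lemma \ref{FewClosed} the union of these loci over all $U \in \cC_a$ is not dense. There are only finitely many pairs $(a, j)$. Hence for general $V$, every pair which occurs satisfies $j (\ell - v + j) \le (n+1) \ell$; that is, $\ell (j - n - 1) \le j (v - j)$.
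\end{proof}

\noindent We are ready for the central result. Write $\alpha := \frac{n}{2n+1}$.

\begin{theorem} \label{Threshold}
Suppose that $16^{2n+1} \le v \le N$ and $v + (n + 130) v^\alpha \le \nu(H)$. Then a general subspace $V \subseteq H$ of dimension $v$ is Chow stable.
\end{theorem}

\begin{proof}
Set $x := v^{\alpha - 1}$ and $r := n + 1 + \lceil 1/x \rceil$. The assumption $v \ge 16^{2n+1}$ gives $1/x \ge 16^{n+1}$ and $v^{\alpha/n} \ge 16$, whence
\begin{equation} \label{Numerics}
(n + 130) x \ \le \ 1 , \qquad \frac{r}{v} \ \le \ 2 v^{-\alpha} \ \le \ 1 \qquad \hbox{and} \qquad 8 v^{-\alpha/n} \ \le \ \frac{1}{2} .
\end{equation}
Let $V$ be as in Proposition \ref{Transversality}, and let $F$ be a nontrivial filtration of $V$ with weights $w_1 \ge \cdots \ge w_v$. We must show that $E(F) > \avg F$. Put
\[
b \ := \ w_r , \qquad T \ := \ w_1 - b \qquad \hbox{and} \qquad D \ := \ b - \avg F_b .
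\]
Then $T$ and $D$ are nonnegative and not both zero. As fewer than $r$ weights exceed $b$, we have
\begin{equation} \label{AvgBound}
\avg F \ \le \ b - D + \frac{r}{v} \, T \ \le \ b - D + 2 v^{-\alpha} T .
\end{equation}
Let $G$ be the filtration of $H$ given by Lemma \ref{Saturation}.

\medskip

\noindent \underline{Step 1.} We bound $E(G_b)$ from below. For $\lambda \le b$, the space $G^\lambda$ is integrally closed, and
\[
\dim (G^\lambda \cap V) \ \ge \ \dim F^\lambda \ \ge \ r \ \ge \ n + 1 + \frac{1}{x} .
\]
By Proposition \ref{Transversality}, therefore,
\[
N - \dim G^\lambda \ \le \ \left( 1 + (n+1) x \right) \left( v - \dim F^\lambda \right) .
\]
Integrating over $\lambda \le b$ and using (\ref{LayerCake}), we get
\[
N \left( b - \avg G_b \right) \ \le \ \left( 1 + (n+1) x \right) v D .
\]
By hypothesis, $\nu(H) \ge v \left( 1 + (n + 130) x \right)$. So Definition \ref{DefnNu}, applied to $G_b$, together with (\ref{Numerics}), yields
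\begin{equation} \label{TruncBound}
b - E(G_b) \ \le \ \frac{1 + (n+1) x}{1 + (n + 130) x} \cdot D \ \le \ \left( 1 - \frac{129}{2} \, x \right) D .
\end{equation}

\medskip

\noindent \underline{Step 2.} We restore the weights above $b$. By (\ref{TruncBound}), Lemma \ref{Truncation} applies to $G$ with $\delta = D$. Recall that $E(G) = E(F)$ and $\max G = b + T$. Writing $y := \frac{T}{T + 2D}$, we obtain from (\ref{AvgBound}) and (\ref{TruncBound}) that
\begin{equation} \label{KeyIneq}
E(F) - \avg F \ \ge \ \frac{129}{2} \, x D + \left( \frac{y^n}{2(n+1)} - 2 v^{-\alpha} \right) T .
\end{equation}

\medskip

\noindent \underline{Step 3.} We check that the right hand side of (\ref{KeyIneq}) is positive. If $y^n > 4 (n+1) v^{-\alpha}$, then $T > 0$ and this is clear.

Otherwise, since $4(n+1) \le 8^n$, we have $y \le 8 v^{-\alpha/n} \le \frac{1}{2}$. In particular $D > 0$, and
\[
T \ = \ \frac{2 D y}{1 - y} \ \le \ 4 D y \ \le \ 32 \, v^{-\alpha/n} D .
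\]
As $\alpha + \frac{\alpha}{n} = 1 - \alpha$, it follows that $2 v^{-\alpha} T \le 64 \, x D$. So the right hand side of (\ref{KeyIneq}) is at least $\frac{1}{2} x D > 0$.

In both cases $E(F) > \avg F$. By Theorem \ref{Criterion}, the subspace $V$ is Chow stable.
\end{proof}

Here is a first consequence, valid for arbitrary singularities.

\begin{corollary} \label{AnyVariety}
Let $X$ be any projective variety of dimension $n$, and $L \to X$ a very ample line bundle. Let $0 < \varepsilon < 1$. Then for $m \gg 0$, a general subspace of $H^0(X, L^m)$ of dimension $\left\lfloor (1 - \varepsilon) \binom{m+n}{n} \right\rfloor$ defines a Chow stable embedding of $X$.
\end{corollary}

\begin{proof}
Choose a finite map $f \colon X \to \PP^n$ with $f^* \cO(1) \cong L$. The subspace $f^* H^0(\PP^n, \cO(m))$ maps $X$ onto a Veronese variety, which is Chow semistable by \cite[{\S} 5]{Kem}. By Proposition \ref{Necessary}, we have $\nu \left( H^0(X, L^m) \right) \ge \binom{m+n}{n}$. As $\alpha < 1$, Theorem \ref{Threshold} applies for $m \gg 0$. Lastly, a general subsystem of a very ample system is an embedding once its dimension exceeds a bound depending only on $n$ and on the dimensions of the tangent spaces of $X$.
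\end{proof}

\section{K-semistable manifolds} \label{Manifolds}

From now on, $X$ is smooth of dimension $n \ge 2$, and we use the notation of {\S} \ref{RecallK}. Recall that $c_m$ is the smallest codimension of a Chow semistable generating subspace of $H_m$. Set
\[
A \ := \ \frac{L^n}{2 \cdot n!} .
\]

\subsection{Estimates for the stable rank}

Part (a) below follows the argument of Donaldson \cite{Don05}, applied to the largest eigenvalue of the moment map.

\begin{proposition} \label{Estimates} \quad
\begin{enumerate}
\item[(a)] For each K\"ahler form $\omega \in c_1(L)$, we have
\[
N_m - \nu(H_m) \ \le \ A \left( \bS - \min_X S(\omega) \right) m^{n-1} + O(m^{n-2}) .
\]
\item[(b)] A test configuration with $\DF < 0$ has $J > 0$, and for sufficiently divisible $m$ it gives
\[
N_m - \nu(H_m) \ \ge \ A \cdot \frac{-\DF}{J} \cdot m^{n-1} - O(m^{n-2}) .
\]
\end{enumerate}
\end{proposition}

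\begin{proof}
(a) Choose a Hermitian metric $h$ on $L$ whose first Chern form is $\omega$. Give $H_m$ the $L^2$ inner product defined by $h^m$ and $\omega^n / n!$. For an orthonormal basis $s_i$, the Bergman function $B_m := \sum_i |s_i|^2_{h^m}$ satisfies
\[
B_m \ = \ m^n + \frac{S(\omega)}{2} \, m^{n-1} + O(m^{n-2})
\]
in the $C^2$ norm \cite{Zel}, \cite{Lu}. Therefore,
\[
\omega_\FS \ = \ m \omega + \frac{i}{2\pi} \partial \bar{\partial} \log B_m \ = \ m \left( \omega + O(m^{-2}) \right) .
\]
For a unit vector $s \in H_m$, we obtain
\[
\mu(s) \ = \ \frac{1}{m^n L^n} \int_X \frac{|s|^2_{h^m}}{B_m} \, \omega_\FS^n \ \le \ \frac{n!}{L^n} \cdot \frac{1 + O(m^{-2})}{\min_X B_m} ,
\]
where the error term is independent of $s$. By Proposition \ref{MomentMap},
\[
\nu(H_m) \ \ge \ \frac{L^n}{n!} \left( m^n + \frac{\min_X S(\omega)}{2} \, m^{n-1} \right) - O(m^{n-2}) .
\]
Subtracting this from (\ref{RR}) gives (a).

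(b) By (\ref{TestConfig}), for large and divisible $m$ we have
\[
\max F_{(m)} \ \ge \ \avg F_{(m)} \ > \ E(F_{(m)}) ,
\]
so $J > 0$. Applying Definition \ref{DefnNu} to $F_{(m)}$, we find
\[
\nu(H_m) \ \le \ N_m \cdot \frac{mJ + \frac{1}{2} \DF + O(m^{-1})}{mJ} .
\]
Now (b) follows from (\ref{RR}).
\end{proof}

\subsection{A characterisation of K-semistability}

The hypothesis $n \ge 2$ is used through the inequality $n\alpha < n - 1$, which gives
\begin{equation} \label{SmallError}
(n + 130) \, N_m^\alpha \ = \ o(m^{n-1}) .
\end{equation}

\begin{theorem} \label{Bounds}
Let $(X, L)$ be a polarised manifold of dimension $n \ge 2$.
\begin{enumerate}
\item[(a)] Let $\omega \in c_1(L)$ be a K\"ahler form, and let $\gamma > A \left( \bS - \min_X S(\omega) \right)$. Then for $m \gg 0$, a general subspace of $H_m$ of any codimension at least $\gamma m^{n-1}$ and dimension at least $16^{2n+1}$ defines a Chow stable embedding of $X$.
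\item[(b)] For every test configuration with $\DF < 0$ and every K\"ahler form $\omega \in c_1(L)$, we have
\[
A \cdot \frac{-\DF}{J} \ \le \ \limsup_{m \to \infty} \frac{c_m}{m^{n-1}} \ \le \ A \left( \bS - \min_X S(\omega) \right) .
\]
The right hand inequality holds also when there is no such test configuration.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) By Proposition \ref{Estimates} (a) and (\ref{SmallError}), for $m \gg 0$ every $v \le N_m - \gamma m^{n-1}$ satisfies $v + (n + 130) v^\alpha \le \nu(H_m)$. So stability follows from Theorem \ref{Threshold}. As $H_m$ is very ample and $v \ge 2n + 2$, a general subspace of dimension $v$ embeds $X$.

(b) The right hand inequality follows from (a). By Proposition \ref{Necessary} we have $c_m \ge N_m - \nu(H_m)$, so the left hand inequality follows from Proposition \ref{Estimates} (b).
\end{proof}

\begin{theorem} \label{Characterisation}
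Let $(X, L)$ be a polarised manifold of dimension $n \ge 2$. The following are equivalent.
\begin{enumerate}
\item $(X, L)$ is K-semistable.
\item $c_m = o(m^{n-1})$.
\item For each $\varepsilon > 0$ and all $m \gg 0$, a general subspace of $H_m$ of any codimension at least $\varepsilon m^{n-1}$ and dimension at least $16^{2n+1}$ is Chow stable.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1) \Rightarrow (3)$: Fix a K\"ahler form $\chi \in c_1(L)$. By Theorem \ref{Analytic}, for each $0 < t < 1$ there is a K\"ahler form $\omega \in c_1(L)$ with
\[
S(\omega) \ = \ \bS + \frac{1 - t}{t} \left( \tr_\omega \chi - n \right) \ > \ \bS - \frac{n (1 - t)}{t} .
\]
Taking $t$ close to $1$, we can arrange that $A \left( \bS - \min_X S(\omega) \right) < \varepsilon$. Now apply Theorem \ref{Bounds} (a).

$(3) \Rightarrow (2)$: For $m \gg 0$ we have $c_m \le \lceil \varepsilon m^{n-1} \rceil$, and $\varepsilon$ is arbitrary.

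$(2) \Rightarrow (1)$: By Theorem \ref{Bounds} (b), no test configuration has $\DF < 0$.
\end{proof}

\begin{remark}
Suppose that $X$ is Fano and $L = K_X^{-1}$. Then Theorem \ref{Analytic} may be replaced by Li's result \cite{Li} that a K-semistable Fano manifold has K\"ahler forms $\omega \in c_1(X)$ with $\rho > t \omega$ for all $t < 1$. Indeed, such a form has $S(\omega) > tn = t \bS$.
\end{remark}

\begin{remark}
If $c_1(L)$ contains a metric of constant scalar curvature, then Proposition \ref{Estimates} (a) and Theorem \ref{Threshold} give directly the stronger estimate
\[
c_m \ = \ O \left( m^{n-2} + m^{n^2/(2n+1)} \right) .
\]
For the asymptotically unstable K\"ahler--Einstein sevenfold of \cite{OSY}, a general projection from $O(m^5)$ points is therefore Chow stable. By \cite{Zha}, the resulting embeddings can be balanced.
\end{remark}

\section{A surface for which the bounds are sharp} \label{Example}

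Let $X$ be the blowup of $\PP^2$ at a point $p$, and let $L = K_X^{-1}$. Here $L^2 = 8$, so $A = 2$; and $\bS = 2$. We identify $H_m$ with the space of plane forms of degree $3m$ having multiplicity at least $m$ at $p$. Thus $N_m = (2m + 1)^2$.

\begin{proposition}
For this surface, $c_m \ge \frac{2m+1}{5}$ for all $m \ge 1$, and $c_m / m \to \frac{2}{5}$ as $m \to \infty$.
\end{proposition}

\begin{proof}
Filter $H_m$ by multiplicity at $p$. The weight $j$ occurs $j + 1$ times for $m \le j \le 3m$. This filtration $F$ comes from a $\C^*$-action on $(X, L)$, so by (\ref{TestConfig}) we have
\[
E(F) \ = \ m \cdot \frac{\int_1^3 \theta^2 \, d\theta}{\int_1^3 \theta \, d\theta} \ = \ \frac{13m}{6} .
\]
Hence $\max F - E(F) = \frac{5m}{6}$. On the other hand,
\[
N_m \left( \max F - \avg F \right) \ = \ \sum_{j=m}^{3m} (3m - j)(j + 1) \ = \ \frac{m (2m + 1)(5m + 2)}{3} .
\]
It follows that $\nu(H_m) \le (2m + 1) \left( 2m + \frac{4}{5} \right)$. By Proposition \ref{Necessary}, we obtain $c_m \ge \frac{2m+1}{5}$.

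For the upper bound we use Calabi's construction \cite{Cal}, in the form given in \cite{HS}. Let $P$ be a smooth function on $[1, 3]$ which is positive on $(1, 3)$ and satisfies
\begin{equation} \label{Boundary}
P(1) \ = \ P(3) \ = \ 0 , \qquad P'(1) \ = \ 1 \qquad \hbox{and} \qquad P'(3) \ = \ -3 .
\end{equation}
Then $P(\theta) / \theta$ is the momentum profile of a $\mathrm{U}(2)$-invariant K\"ahler form in $c_1(X)$, with scalar curvature $(2 - P''(\theta)) / \theta$.

Fix $\frac{6}{5} < s < \frac{9}{5}$, and set
\[
P_s (\theta) \ := \ (\theta - 1)(3 - \theta) \left( \frac{s (\theta + 4)}{6} - 1 \right) .
\]
This is positive on $(1, 3)$, and
\[
2 - P_s''(\theta) \ = \ s \theta , \qquad P_s'(1) \ = \ \frac{5s}{3} - 2 \ < \ 1 , \qquad P_s'(3) \ = \ 2 - \frac{7s}{3} \ > \ -3 .
\]
In view of the last two inequalities, there is a smooth concave function $Q$ on $[1, 3]$, vanishing at both endpoints, such that $P := P_s + Q$ satisfies (\ref{Boundary}). As $Q \ge 0$ and $Q'' \le 0$, the function $P$ defines a K\"ahler form with scalar curvature at least $s$. By Theorem \ref{Bounds} (b), we have $\limsup c_m / m \le 2 (2 - s)$. Letting $s$ tend to $\frac{9}{5}$ completes the proof.
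\end{proof}

\end{document}
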